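\documentclass[10pt, reqno]{amsart}

\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ph}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}

\begin{document}

\title[On the growth of Dehn functions of periodic groups]
{On the growth of Dehn functions of free Burnside groups and of the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dehn functions, counting vertices, edges or faces of van Kampen diagrams, of the standard minimal presentation of the free Burnside group $B(m,n)$. For large odd $n$ and every admissible choice of the defining words, we prove that these functions lie between $x^{1+1/\log_2 n}$ and $x^{1+(1+o(1))/\log_2 n}$, where $o(1)$ tends to $0$ as $n\to\infty$. For large $n$ divisible by $2^9$ we obtain the upper bound $x^{1+2/\log_2 n}$. This improves the bound $x^{19/12}$ of Grigorchuk and Ivanov, proves their conjecture that the exponent tends to $1$, and gives the exact rate of convergence for odd $n$.

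We also prove that the Dehn functions of Lysenok's presentation of the first Grigorchuk group are quadratic.
\end{abstract}
\maketitle

\section{Introduction}

Consider a group presentation
\begin{equation}\label{pr}
G=\langle\ \A\ \|\ \R\ \rangle
\end{equation}
in which $\A=\{a_1,\dots,a_m\}$ is finite and the set $\R$ of cyclically reduced relators may be infinite. We write $F(\A)$ for the free group on $\A$ and $\ph(p)$ for the label of a path $p$ in a van Kampen diagram. For a word $W$ that is trivial in $G$ and $j\in\{0,1,2\}$, let $L_j(W)$ be the least number of $j$-cells in a diagram over \eqref{pr} with boundary label $W$. Following Grigorchuk and Ivanov \cite{GI}, we call
$$
f_j(x)=\max\{\,L_j(W)\mid W=1\text{ in }G,\ |W|\le x\,\}
$$
the {\em Dehn $j$-function} of \eqref{pr}. Thus $f_2$ is the usual Dehn function. The notation $f\preccurlyeq g$ means that $f(x)\le Cg(Cx)+Cx$ for some $C$ and all $x$, and $f\simeq g$ means that $f\preccurlyeq g\preccurlyeq f$.

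By \cite[Theorem 1.4]{GI}, we have $f_0,f_2\le 2f_1$, and $f_0\simeq f_1$ when no relator has length $1$. To estimate all three functions for the presentations below, it therefore suffices to bound $f_1$ from above and $f_2$ from below. Van Kampen's lemma and a count of edges show that
\begin{equation}\label{L1}
L_1(W)\le \tfrac12\Big(|W|+\sum_i|R_i|\Big)\quad\text{if}\quad W=\prod_i X_iR_i^{\pm1}X_i^{-1}\ \text{in }F(\A),\ R_i\in\R .
\end{equation}

\medskip

Our main results concern the free Burnside group $B(m,n)=F(\A)/F(\A)^n$, where $m\ge2$. Fix any total order on words in which shorter words precede longer ones. Define the {\em period} $A_i$ to be the first word of infinite order in $\langle\,\A\,\|\,A_1^n,\dots,A_{i-1}^n\,\rangle$. Ol'shanskii \cite{Ol82}, for odd $n>10^{10}$, and Ivanov \cite{Iv94}, for $n\ge2^{48}$ odd or divisible by $2^9$, proved that all $A_i$ exist and that
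\begin{equation}\label{prB}
B(m,n)=\langle\ \A\ \|\ A_1^n,\ A_2^n,\ \dots\ \rangle
\end{equation}
is a presentation with independent relators. Denote its Dehn functions by $f_{j,B}$.

Storozhev \cite[Section 28.2]{Ol89} found a cubic upper bound for $f_{2,B}$ when $n$ is odd. Grigorchuk and Ivanov \cite[Theorem 1.10]{GI} proved that $f_{1,B}(x)\le x^{19/12}$ and conjectured an upper bound $x^{1+\e_n}$ with $\e_n\to0$. In \cite[Problem 1.12]{GI} they also asked for a nontrivial lower bound. We prove the following.

\begin{theorem}\label{T1}
For every $\eta>0$ there is $n_0$ with the following property. If $n\ge n_0$ is odd and $m\ge2$, then, for every choice of the order that defines \eqref{prB},
$$
x^{1+\frac{1}{\log_2 n}}\ \preccurlyeq\ f_{j,B}(x)\ \preccurlyeq\ x^{1+\frac{1+\eta}{\log_2 n}},\qquad j=0,1,2 .
$$
\end{theorem}

\begin{theorem}\label{T2}
If $n$ is sufficiently large and divisible by $2^9$, and $m\ge 2$, then, for every choice of the order,
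$f_{j,B}(x)\preccurlyeq x^{1+2/\log_2 n}$ for $j=0,1,2$.
\end{theorem}

So the conjecture is true, and for odd $n$ the best possible $\e_n$ is asymptotic to $1/\log_2n$. In particular, no choice of the periods gives a bound of the form $x(\log x)^C$ for large odd $n$. Both halves of Theorem~\ref{T1} have the same source. In passing from one layer of faces of a diagram to the next, the perimeter of a face is divided by about $n$, while the total perimeter can double.

The conjecture of \cite{GI} was suggested by an unpublished result of Mikhailov, reported in \cite{OS}. It gives a bound $x^{1+\e_n}$, for odd $n$, for the {\em verbal Dehn function} $f_{z^n}(x)$. This is the least number such that every word of length $\le x$ that is a law in groups of exponent $n$ is freely equal to a product $\prod X_iY_i^{\pm n}X_i^{-1}$ with $\sum|Y_i|\le f_{z^n}(x)$. Here the words $Y_i$ are arbitrary, whereas in \eqref{prB} they are prescribed. Part (a) of the next statement makes Mikhailov's bound quantitative and extends it to even exponents. Part (b) answers a question in \cite[Section 1]{GI} about different exponents.

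\begin{corollary}\label{C}
$(\mathrm a)$ The upper bounds of Theorems~\ref{T1} and~\ref{T2} hold for $f_{z^n}(x)$.

$(\mathrm b)$ If $n$ is a sufficiently large odd number and $n'\ge n^2$ is odd, then the Dehn $j$-functions of the presentations \eqref{prB} of $B(m,n)$ and $B(m',n')$ are not equivalent.
\end{corollary}

We mention two related recent papers. Osin and Rybak \cite{OR} computed the Dehn spectrum of $B(m,n)$ for large odd $n$. That invariant allows all relations up to a given length, so it does not depend on \eqref{prB}. Kapovich \cite{Ka} studied Dehn functions of infinite presentations by means of conjugation invariant homomorphisms on the normal closure of the relators. We use a homomorphism of this kind to bound areas from below, an idea that goes back at least to \cite{BMS}. Our extremal diagrams are self-similar, somewhat like the snowflake diagrams of Brady and Bridson \cite{BB}.

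\medskip

The second group in \cite[Problem 1.12]{GI} is the Grigorchuk $2$-group $\Ga$ of \cite{G80}, with Lysenok's presentation \cite{Lys85}
\begin{equation}\label{prG}
\Ga=\langle\ a,b,c,d\ \|\ a^2,\ b^2,\ c^2,\ d^2,\ bcd,\ \sigma^i((ad)^4),\ \sigma^i((adacac)^4),\ i\ge0\ \rangle ,
\end{equation}
where $\sigma$ is the substitution $a\mapsto aca$, $b\mapsto d$, $c\mapsto b$, $d\mapsto c$. The upper bound $Cx^2\log_2x$ for its Dehn functions $f_{j,\Ga}$ is \cite[Theorem 1.8]{GI}. For this group we solve the problem completely.

\begin{theorem}\label{T3}
For the presentation \eqref{prG}, $f_{j,\Ga}(x)\simeq x^2$, $j=0,1,2$.
\end{theorem}

For Burnside groups our results leave two questions open. The second remains because the homomorphism used for the lower bound is available to us only for odd $n$.

\begin{problem}
Determine the exact growth rate of $f_{j,B}$ for a fixed large odd $n$. Prove a superlinear lower bound for even $n$.
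\end{problem}

\section{Proofs of the upper bounds in Theorems~\ref{T1} and~\ref{T2}}

We use reduced diagrams and contiguity subdiagrams as in \cite{Ol89} for odd $n$ and as in \cite{Iv94} for even $n$. Auxiliary $0$-cells and $0$-edges are never counted. Every word that is trivial in $B(m,n)$ bounds a reduced disk diagram, and subdiagrams of reduced diagrams are reduced.

The construction in \cite[Section 18.1]{Ol89} is phrased differently from \eqref{prB}. Let $G(i-1)$ be defined by the relators chosen before step $i$. At step $i$ one takes any maximal set of words of length $i$ such that, in $G(i-1)$, none is conjugate to a power of a shorter word and no two are conjugate up to inversion. The $n$th powers of these words are added as relators. For every presentation obtained in this way with large odd $n$, we have the following fact, in which $\N=F(\A)^n$; see \cite[Theorem 31.1]{Ol89} and \cite{AO}.
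\begin{equation}\label{free}
\N/[F(\A),\N]\ \text{ is a free abelian group with basis the relators.}
\end{equation}

\begin{lemma}\label{L21}
For large odd $n$, the presentation \eqref{prB} is one of those constructed in \cite[Section 18.1]{Ol89}.
\end{lemma}

\begin{proof}
Suppose that the periods of length $<i$ are an admissible choice for the steps before $i$. In $G(i-1)$ all words of length $<i$ have finite order and the periods of length $i$ have infinite order. Moreover, $A_s$ has infinite order modulo the earlier relators, so it is not conjugate in $G(i-1)$ to $A_r^{\pm1}$ with $r<s$. Hence the periods of length $i$ form an admissible set, except perhaps for maximality. If another word $W$ of length $i$ could be added, we could complete the construction with $W^n$ as a relator. But $W$ has finite order modulo the relators $A_s^n$ with $|A_s|\le i$, contrary to \eqref{free}.
\end{proof}

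A contiguity subdiagram of a face $\Pi$ to a boundary section, or to another face, has boundary $bucq$. Here $q$ is an arc of $\p\Pi$, the {\em outer arc} $u$ lies on the section or on the other face, and $b,c$ are the {\em side arcs}. The {\em degree} of the subdiagram is $|q|/|\p\Pi|$.

We need four known properties of a reduced disk diagram $\D$. They involve a number $0<\delta\le0.01$ and an integer $N$ that do not depend on $m$, $n$ or the order. Put
$$
\rho=1-5\delta,\qquad \gamma=N/n ,
$$
so that $\gamma|\p\Pi|=N|A|$ for a face $\Pi$ with period $A$.

\begin{enumerate}
\item[(D1)] If $\D$ has a face and $\p\D$ is divided into at most four sections, then some face has disjoint contiguity subdiagrams to the sections, at most one to each, whose degrees add up to more than $1-\delta$.
\item[(D2)] The side arcs of a contiguity subdiagram of $\Pi$ have length at most $\gamma|\p\Pi|$.
\item[(D3)] If a disk subdiagram has boundary $qt$, where $q$ is an arc of a face outside it, then $\rho|q|\le|t|$. Also, $\rho|\p\Pi|\le|\p\D|$ for every face $\Pi$ of $\D$.
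\item[(D4)] If a contiguity subdiagram of a face to another face $\Pi$ has degree at least $5\delta$, then its outer arc has length at most $\gamma|\p\Pi|$.
\end{enumerate}

For every $\delta$ there is $N$ such that (D1)--(D4) hold for all large odd $n$. Indeed, reduced diagrams are A-maps \cite[Lemma 19.4]{Ol89}, and the parameters of an A-map may be taken as small as we wish before $n$ is chosen. Then (D1) is Corollary 16.1 of \cite{Ol89}, (D2) comes from Lemma 15.3, (D3) follows from Theorem 17.1 and Corollary 17.1, and (D4) follows from condition A3.

For $n\ge2^{48}$ divisible by $2^9$, the four properties hold with $\delta=0.01$. See Lemmas 3.1, 5.7, 6.1, 6.2, 9.2 and 9.8 of \cite{Iv94}; property (D4) is the small cancellation property of reduced diagrams established there.

It matters that the bound in (D2) is a constant multiple of $|A|$. In both sources this comes from the definition of a bond. A side arc of positive length consists of an arc of the principal face $\pi$ of a bond and of two side arcs of $\pi$. The degree of contiguity of $\pi$ to $\Pi$ is at least a fixed constant, and so $|\p\pi|$ is at most a constant multiple of $|A|$.

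We take $n$ so large that $\gamma\le\delta/4$. By (D2) and (D3), the outer arc $u$ of a contiguity subdiagram of degree $\psi$ of a face $\pi$ satisfies
\begin{equation}\label{outer}
|u|\ge(\rho\psi-2\gamma)|\p\pi| .
\end{equation}
In particular, $|u|\ge4\delta|\p\pi|$ if $\psi\ge5\delta$.

\begin{lemma}\label{L22}
Let $\D$ be a reduced disk diagram with at least one face. Then some face $\Pi$ has a contiguity subdiagram $\Theta$ to $\p\D$, of degree at least $1-16\delta$, in which every face has perimeter at most $\delta^{-1}\gamma|\p\Pi|$.
\end{lemma}

\begin{proof}
By (D1), there are pairs $(\Pi,\Theta)$ of degree at least $1-16\delta$. Choose one in which $\Theta$ has the fewest faces. Let $u_0$ be its outer arc, and put $s=\gamma|\p\Pi|$, which is an integer.

Call a disk subdiagram $E$ of $\Theta$ a {\em strip} if $\p E=bucq$, where $u$ is a subpath of $u_0$, $|b|,|c|\le s$, and $q$ is either trivial or an arc of a face outside $E$ of perimeter at most $|\p\Pi|$. By (D2), $\Theta$ is a strip. We show, by induction on the number of faces, that all faces of a strip $E$ have perimeter at most $s/\delta$.

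Apply (D1) to the sections $b,u,c,q$ of $\p E$. We obtain a face $\pi$, of perimeter $\lambda$, and contiguity subdiagrams $\Theta_b,\Theta_u,\Theta_c,\Theta_q$, some of which may be absent. By the choice of $\Theta$, the degree of $\Theta_u$ is less than $1-16\delta$. So one of the other three has degree greater than $5\delta$. Its outer arc has length at most $s$, by $|b|,|c|\le s$ or by (D4). Now \eqref{outer} gives
\begin{equation}\label{lam}
\lambda\le s/(4\delta)\le|\p\Pi| .
\end{equation}

The rest of $E$ consists of disk subdiagrams, which we call {\em gaps}, lying between consecutive contiguity subdiagrams of $\pi$. A gap is bounded by a subpath of $\p E$ and by a {\em cut}, made of two side arcs and an arc of $\p\pi$. A cut has length at most $(\delta+2\gamma)\lambda\le2\delta\lambda\le s/2$.

Consider $\Theta_b$, $\Theta_c$, $\Theta_q$ and the gaps between them that do not involve the section $u$. Each is bounded by a subpath of $q$, possibly trivial, and a path of length at most
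$$
|b|+|c|+(1+2\gamma)\lambda\le3s+\lambda\le0.28\,s/\delta .
$$
By (D3), its faces have perimeter at most $\rho^{-1}(1+\rho^{-1})\cdot0.28\,s/\delta<s/\delta$.

It remains to check that the other pieces are strips, since they have fewer faces than $E$. For $\Theta_u$ this follows from (D2) and \eqref{lam}.

Suppose that $\Theta_u$ is present, and consider the gap that follows it in the direction of $c$. The gap on its other side is symmetric. If the next contiguity subdiagram is $\Theta_c$ or $\Theta_q$, then the gap is a strip in which the cut plays the role of $b$. Otherwise $\Theta_c$ and $\Theta_q$ are absent, so the outer arc of $\Theta_b$ has length at least $4\delta\lambda$. The cut and the part of $b$ that bounds the gap then form a path of length at most $|b|-4\delta\lambda+2\delta\lambda\le s$. Again the gap is a strip.

Finally, suppose that $\Theta_u$ is absent, and consider the gap whose boundary contains $u$. Let $y$ be the least subpath of $cqb$ that contains all the outer arcs, and let $t$ be the number of edges of $y$ in $b$ and $c$. The path $y$ and the cut bound a disk containing $\pi$. Both parts of (D3), applied to this disk, give
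$$
\rho\lambda\le(1+\rho^{-1})(t+2\delta\lambda),
$$
whence $t>2\delta\lambda$. If $y$ has edges in both $b$ and $c$, then the complement of $u$ in the boundary of the gap has length at most $|b|+|c|-t+2\delta\lambda\le2s$. Dividing it into two parts, we get a strip with trivial $q$. If $y$ has no edges in $c$, then the gap is bounded by $uc$, a subpath of $q$, and a path of length at most $|b|-t+2\delta\lambda\le s$. So it is a strip. The case in which $y$ has no edges in $b$ is symmetric.
\end{proof}

Let $S(\D)$ be the sum of the perimeters of the faces of $\D$. Put
\begin{equation}\label{eps}
K=\frac{\delta}{\gamma}=\frac{\delta n}{N},\qquad \mu=\frac12-20\delta,\qquad \e=\frac{\log_2(1/\mu)}{\log_2K}.
\end{equation}
Thus $K^{-\e}=\mu$, and $0<\e<1$ because $K\ge4$.

\begin{lemma}\label{L23}
If $M\ge1$ and all faces of a reduced disk diagram $\D$ have perimeter at most $M$, then $S(\D)\le\delta^{-1}M^{\e}|\p\D|$.
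\end{lemma}

\begin{proof}
We use induction on the number of faces, for all $M$ at once. Take $\Pi$ and $\Theta$ from Lemma~\ref{L22}. Let $\lambda=|\p\Pi|$, let $u$ be the outer arc of $\Theta$, and let $\D'$ be the diagram left after removing $\Pi$ and $\Theta$. By \eqref{outer} and (D2),
$$
|u|\ge(1-22\delta)\lambda,\qquad |\p\Theta|\le|u|+(1+\delta)\lambda,\qquad |\p\D'|\le|\p\D|-|u|+17\delta\lambda .
$$
Hence
$$
|\p\D'|+\mu|\p\Theta|\le|\p\D|+(-1+39\delta+2\mu)\lambda=|\p\D|-\delta\lambda .
$$
The faces of $\Theta$, if there are any, have perimeter at most $M/K$. By the induction hypothesis,
$$
S(\D)=\lambda+S(\D')+S(\Theta)\le\lambda+\delta^{-1}M^\e\big(|\p\D'|+\mu|\p\Theta|\big)\le\delta^{-1}M^\e|\p\D| .\qedhere
$$
\end{proof}

{\em Proof of the upper bounds.} Let $\D$ be a reduced diagram for a word $W$ of length at most $x$. By (D3), Lemma~\ref{L23} applies with $M=x/\rho$, and so
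\begin{equation}\label{mass}
S(\D)\le2\delta^{-1}x^{1+\e}.
\end{equation}
The word $W$ is a product of conjugates of the labels of the faces of $\D$. Hence \eqref{L1} gives $f_{1,B}(x)\preccurlyeq x^{1+\e}$.

For fixed $\delta$, formula \eqref{eps} shows that $\e\log_2n\to\log_2(1/\mu)$ as $n\to\infty$. For odd $n$, choose $\delta$ so that this limit is less than $1+\eta$. For even $n$ we have $\delta=0.01$, and the limit is $\log_2(10/3)<2$. \qed

\section{Proofs of the lower bound in Theorem~\ref{T1} and of Corollary~\ref{C}}

In this section $n$ is a large odd number. We add the following consequence of \cite[Theorem 16.2]{Ol89} to our list.

\begin{enumerate}
\item[(D5)] If a reduced disk diagram $\D$ has a face, then some face $\Pi$, with period $A$, has a contiguity subdiagram to $\p\D$ that contains no faces, has side arcs of length $0$, and meets $\p\Pi$ in an arc of length at least $50|A|$.
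\end{enumerate}

Call a word {\em listed} if it is a cyclic permutation of a period or of the inverse of a period. By the minimality of periods, a listed word $A$ is cyclically reduced and is not a proper power. It is also geodesic in $B(m,n)$. Indeed, if $A$ were equal to a shorter word, then by (D3) the equality would follow from relators with periods shorter than $A$. Modulo these relators, the shorter word has finite order and $A$ does not.

An {\em $A$-periodic} word is a subword of a positive power of $A$. We use the theorem of Fine and Wilf \cite{FW}: a word of length at least $d+d'$ with periods $d$ and $d'$ has period $\gcd(d,d')$. In particular, suppose that $A$ and $A'$ are not proper powers and that some word of length at least $|A|+|A'|$ is both $A$-periodic and $A'$-periodic. Then $A'$ is a cyclic permutation of $A$.

Put $y_0=a_1$, $y_1=a_2$, $y_2=a_1^{-1}$, $y_3=a_2^{-1}$, with subscripts modulo $4$, and let
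$$
B_0=y_0y_1y_2y_3 .
$$
Property (D5), applied to a diagram for $B_0^n$, and the theorem of Fine and Wilf show that $B_0$ is listed. By \eqref{free}, there is a homomorphism $\chi:\N\to\mathbb Z$ that is invariant under conjugation in $F(\A)$, satisfies $\chi(B_0^n)=1$, and vanishes on the $n$th powers of all periods not conjugate to $B_0^{\pm1}$ in $F(\A)$. Clearly,
\begin{equation}\label{chi}
|\chi(W)|\le L_2(W)\qquad\text{for }W\in\N .
\end{equation}

We will find pairs of words that are conjugate in $B(m,n)$ up to inversion, and such that the order is forced to list one word of each pair. The other word of the pair is then used to build the next pair.

\subsection*{The construction}
We define words $B_k$ and diagrams $D_k$ over \eqref{prB}. Each $D_k$ is homeomorphic to a disk, and its counterclockwise boundary has label $B_k^n$. Put $\ell_k=n|B_k|$. The diagram $D_0$ is a single face, and $D_{k+1}$ will consist of a ring of copies of $D_k$ around one new face. A copy of $D_j$ is called a {\em $j$-disk}. Consecutive $j$-disks in a ring share one edge, a {\em rung of level $j$}. The two rungs of level $j$ on a $j$-disk separate its boundary into two arcs, its {\em sides}.

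Suppose that $D_0,\dots,D_k$ are built. For each $j<k$, an edge of $\p D_k$ lies on a side of exactly one $j$-disk. Call the edge {\em good} if, for every $j<k$, at least $\ell_j/10$ edges of this side precede it and at least $\ell_j/10$ follow it. For an edge $e$ of $\p D_k$, oriented counterclockwise, let $e+i$ be the edge $i$ steps ahead, and put $e^*=e+\lfloor\ell_k/2\rfloor$.

By Lemma~\ref{L31} below, we can choose $e$ so that $e,e+1,e+2$ and $e^*,e^*+1,e^*+2$ are good. Each of these triples lies on one $0$-disk. Therefore
$$
\ph(e+2)=\ph(e)^{-1},\qquad \ph(e^*+2)=\ph(e^*)^{-1}.
$$

Take copies $D^s$ of $D_k$, $s\in\mathbb Z$, and mark an entry edge and an exit edge on each. For even $s$ these are $e$ and $e^*$. For odd $s$ they are $e^*+2$ and $e+2$. Glue the exit edge of $D^s$ to the inverse of the entry edge of $D^{s+1}$. The result is an infinite simply connected diagram, the {\em ladder} $\La_k$. The glued edges are its rungs of level $k$.

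Write $\p D^s=(\text{entry})\,v_s\,(\text{exit})\,w_s$. The boundary lines of $\La_k$ are $\cdots v_0v_1\cdots$ and $\cdots w_1w_0\cdots$. The sides $v_s,w_s$ have lengths $\lfloor\ell_k/2\rfloor-1$ and $\lceil\ell_k/2\rceil-1$, in an order that alternates with $s$. Thus
\begin{equation}\label{bal}
\Big|\sum_{s\in I}|v_s|-\sum_{s\in I}|w_s|\Big|\le1\qquad\text{for every finite interval }I\subset\mathbb Z .
\end{equation}

For $k\ge1$, put $P_{k+1}=\ph(v_0v_1)$ and $Q_{k+1}=\ph(w_1w_0)$. For $k=0$ we have $\ph(e^*+2)=\ph(e)$, since $n$ is odd. So $\La_0$ is invariant under the shift $s\mapsto s+1$, and we put $P_1=\ph(v_0)$ and $Q_1=\ph(w_0)$.

The quotient of $\La_k$ by the shift $s\mapsto s+2n$, or by $s\mapsto s+n$ if $k=0$, is a {\em ring}. Its boundary components, read with the ring on the left, have labels $P_{k+1}^n$ and $Q_{k+1}^n$. By Lemma~\ref{L34} below, one of the words $P_{k+1},Q_{k+1}$ is listed. Attach a face along the corresponding component. The result is $D_{k+1}$, and $B_{k+1}$ is the other word.

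We have
\begin{equation}\label{len}
\ell_0=4n,\qquad \ell_1=n(2n-1),\qquad \ell_{k+1}=n(\ell_k-2)\quad(k\ge1).
\end{equation}
In particular, $\ell_{k+1}\ge n\ell_k/3$, and $\ell_k$ is odd for $k\ge1$. For $k\ge1$ the diagram $D_k$ contains $n(2n)^{k-1}$ $0$-disks, all with the same orientation. Its other faces have periods longer than $B_0$. Hence
\begin{equation}\label{val}
\chi(B_k^n)=n(2n)^{k-1}\qquad(k\ge1).
\end{equation}
It follows that $B_k$ is not listed for $k\ge1$.

We now justify the two choices in this step, assuming that $D_0,\dots,D_k$ have been built.

\begin{lemma}\label{L31}
There is an arc $I$ of $\p D_k$ with three edges such that $I$ and $I^*=I+\lfloor\ell_k/2\rfloor$ consist of good edges.
\end{lemma}

\begin{proof}
There is nothing to prove if $k=0$. Otherwise we impose the conditions for $j=k-1,\dots,0$ in turn. Suppose that $I$ has $\ell_j-2$ edges, that each of $I,I^*$ lies on the boundary of a $(j+1)$-disk, and that the conditions for larger indices hold.

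Any two consecutive sides of $j$-disks have total length $\ell_j-2$. So at most $0.4\ell_j+4$ edges of $I$ violate the condition for $j$, and they form at most three arcs. The same is true of $I^*$. Hence at least $0.2\ell_j-10$ edges $e$ of $I$, forming at most seven arcs, are such that both $e$ and $e^*$ satisfy the condition. One of these arcs has at least $\ell_j/50$ edges. Both it and its translate lie on sides of $j$-disks. Since $\ell_j/50\ge\ell_{j-1}$ for $j\ge1$ and $\ell_0/50\ge3$, we can continue to the end.
\end{proof}

By the choice of good edges, the rungs of all levels in $\La_k$ are pairwise disjoint. A rung lies on exactly two $0$-disks, and any other edge lies on exactly one. Distinct $j$-disks are disjoint or meet in a rung of level at least $j$.

If consecutive edges of a reduced path have labels $y_i,y_{i'}$, we call $i'-i\pmod4$ the {\em turn} between them. If the two edges lie on a common $0$-disk, then the turn is $+1$ or $-1$, according as they go around it counterclockwise or clockwise. Otherwise they meet at an end of a rung, and the turn is $0$. To see this, let the rung have counterclockwise label $y_i$ on one of its $0$-disks, and hence $y_{i+2}$ on the other. The edge that precedes it on the first and the edge that follows it on the second have labels $y_{i-1}$ and $y_{i+3}=y_{i-1}$.

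No turn equals $2$. So $\La_k$ is {\em folded}: distinct edges with the same initial vertex have distinct labels.

A {\em detour} in a ring or a ladder is a path consisting of a rung, one or more consecutive sides on one boundary component, and another rung. By \eqref{bal}, a detour is not geodesic.

\begin{lemma}\label{L32}
Let $D$ be a $j$-disk in $\La_k$.

$(\mathrm a)$ At most one rung of level $>j$ lies on $D$. If there is one, then neither neighbor of $D$ in its ring has one, and it is joined to each rung of level $j$ of $D$ by a boundary arc of length at most $0.4\ell_j$. Any two rungs of level $\ge j$ on $\p D$ are separated by at least $\ell_j/10$ edges of $\p D$.

$(\mathrm b)$ Every geodesic in $D$ between two vertices of $\p D$ lies in $\p D$.

$(\mathrm c)$ The words $P_{j+1}$ and $Q_{j+1}$ are not proper powers.
\end{lemma}

\begin{proof}
(a) We use downward induction on $j$. The case $j=k$ is clear. For $j<k$, let $D^+$ be the $(j+1)$-disk containing $D$. The rungs of level $>j$ on $D^+$ lie on $\p D^+$ and are separated by at least $\ell_{j+1}/10>\ell_j$ edges. So no two of them lie on the same side, or on consecutive sides, of $j$-disks. The estimates follow from the definition of a good edge, since a side has length at most $\ell_j/2$.

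(b) We use induction on $j$, the case $j=0$ being trivial. The geodesic splits into subpaths, each lying in a $(j-1)$-disk and having its ends on the boundary of that disk. By the induction hypothesis, it runs along sides and rungs of level $j-1$. If it left $\p D$, it would contain a detour.

(c) The cyclic words $P_1$ and $Q_1$ have exactly one zero turn each, so they are not proper powers. Let $j\ge1$, and suppose that $P_{j+1}$ is a proper power of a word of length $d$. Since $|P_{j+1}|=n|B_j|-2$ is odd, $d$ is odd and $d\le|P_{j+1}|/3$. The label of the longer of the two sides that make up $P_{j+1}$ is $B_j$-periodic and has length at least $|P_{j+1}|/2\ge d+|B_j|$. So it has period $\gcd(d,|B_j|)$, which is odd and divides $2$. It is therefore a power of a letter. This is impossible, as a side has nonzero turns. The same argument applies to $Q_{j+1}$.
\end{proof}

The next lemma is the main step.

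\begin{lemma}\label{L33}
Suppose that neither $P_{k+1}$ nor $Q_{k+1}$ is listed. Let $A$ be a listed word, and let $p$ be a path in $\La_k$ with $A$-periodic label and $|p|\ge50|A|$. Then $p$ runs along the boundary of a face whose label, read in the direction of $p$, is a cyclic permutation of $A^n$.
\end{lemma}

\begin{proof}
The path $p$ is reduced. Its subpaths of length at most $|A|$ are geodesic, because $A$ and its cyclic permutations are geodesic in $B(m,n)$ and $\La_k$ is a simply connected diagram over \eqref{prB}.

A maximal subpath of $p$ contained in a rung is a vertex or an edge. Call it a {\em transition} if it is preceded and followed in $p$ by edges of different $0$-disks. Let $T_j$ be the set of transitions at rungs of level $\ge j$. These are exactly the places where $p$ passes from one $j$-disk to another. Note that $T_{k+1}$ is empty.

Say that $T_j$ is {\em periodic on} a subpath $p'$ of $p$ if the following holds: whenever a member of $T_j$ and its shift along $p$ by $\pm|A|$ edges both lie in $p'$, the shift belongs to $T_j$.

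\smallskip
{\em Step 1: the transitions of all levels are periodic.} A vertex of $p$ is a transition exactly when the turn at it is $0$. An edge is a transition exactly when the turns at its ends are $(+1,-1)$ or $(-1,+1)$. Thus $T_0$ is determined by the label of $p$. It is periodic on the path $p_0$ obtained by deleting the first and last edges of $p$.

Suppose that $T_j$ is periodic on $p_j$, that $|p_j|\ge10|A|$, and that $p_j$ contains a member of $T_j$. Call the subpath of $p_j$ between two consecutive members of $T_j$ a {\em passage}. A passage lies in one $j$-disk and has length at most $|A|$, so it is geodesic. By Lemma~\ref{L32}(b), it is a boundary arc of the disk that joins two distinct rungs and contains neither.

If both rungs have level $j$, then the passage is a side and has length at least $\ell_j/2-2$. Otherwise, being geodesic, it has length at most $0.4\ell_j+2$ by Lemma~\ref{L32}(a), and we call it {\em short}. So shortness is determined by length. In both cases the length lies between $\ell_j/10$ and $\ell_j/2$. In particular,
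\begin{equation}\label{scale}
\ell_j\le10|A| .
\end{equation}

By Lemma~\ref{L32}(a), a member of $T_j$ lying between two passages belongs to $T_{j+1}$ if and only if both passages are short. Let $p_{j+1}$ be obtained by deleting $\ell_j$ edges from each end of $p_j$. By periodicity, the first and last members of $T_j$ in $p_j$ are within $\ell_j/2+2$ of its ends. So every member of $T_j$ in $p_{j+1}$ lies between two passages. The lengths of passages repeat periodically, and hence $T_{j+1}$ is periodic on $p_{j+1}$.

By \eqref{scale}, we have deleted at most $1+\ell_0+\dots+\ell_j\le2\ell_j\le20|A|$ edges from each end of $p$. Thus $|p_{j+1}|\ge10|A|$, and the induction continues. Let $j\le k+1$ be the first index for which $p_j$ contains no member of $T_j$.

\smallskip
{\em Step 2: the path follows one boundary component.} If $j=0$, then $p_0$ runs along a $0$-disk. By the theorem of Fine and Wilf, $A$ is a cyclic permutation of $B_0^{\pm1}$.

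Let $j\ge1$. Then $p_j$ lies in one ring of $(j-1)$-disks, or in the ladder if $j=k+1$. All members of $T_{j-1}$ in $p_j$ have level $j-1$. Let $p'$ be the part of $p_j$ from the first of them to the last, so that $|p'|\ge7|A|$. It moves along the ring or ladder in one direction, following sides, and it changes boundary component exactly at those members that are edges.

While $p'$ follows one component it has the ring or ladder on its left, and while it follows the other it has it on its right. Hence successive changes alternate between the turn patterns $(+1,-1)$ and $(-1,+1)$. A shift by $|A|$ preserves the pattern. If there were any change, there would therefore be another strictly between some change and its shift. This would give a detour of length at most $|A|$ in $p$, which is impossible.

So $p'$ follows one component, and its label is $C$-periodic for some $C\in\{P_j^{\pm1},Q_j^{\pm1}\}$. Since $|A|$ is at least the length of a side, $|C|\le3|A|$. By Lemma~\ref{L32}(c) and the theorem of Fine and Wilf, $C$ is a cyclic permutation of $A$, and so $C$ is listed. The hypothesis now excludes $j=k+1$. Since $B_j$ is not listed, the component is the boundary of the central face of a $j$-disk.

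In all cases, a subpath of $p$ of length at least $|A|$ runs along a face with the required label. As $\La_k$ is folded, all of $p$ does so.
\end{proof}

\begin{lemma}\label{L34}
One of the words $P_{k+1}$, $Q_{k+1}$ is listed.
\end{lemma}

\begin{proof}
Suppose not. The boundary of $\La_k$ contains a path with distinct ends whose label $P_{k+1}^n$ is trivial in $B(m,n)$. Among all paths $p$ in $\La_k$ with distinct ends, and all reduced diagrams $\D$ with boundary label $\ph(p)$, choose a pair in which $\D$ has the fewest faces. Since $\La_k$ is folded, $\ph(p)$ is not freely trivial. So $\D$ has a face.

Take $\Pi$ and $A$ as in (D5). Then $p=p'up''$, where $\ph(u)$ is freely equal to a word $V$ with $|V|\ge50|A|$, and $VV'$ is a boundary label of $\Pi$ for some word $V'$. Cancelling backtracks in $u$ gives a path with label $V$. By Lemma~\ref{L33}, this path runs along a face of $\La_k$ with label $VV'$. So the ends of $u$ are also joined by a path $u'$ with label $V'^{-1}$.

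Remove $\Pi$ and its contiguity subdiagram from $\D$. We obtain a reduced diagram with fewer faces and with boundary label $\ph(p'u'p'')$. This contradicts the choice of $p$ and $\D$.
\end{proof}

{\em Proof of the lower bound in Theorem~\ref{T1}.} By Lemmas~\ref{L31} and~\ref{L34}, the construction never stops. By \eqref{chi}, \eqref{len} and \eqref{val},
$$
|B_k^n|\le4n^{k+1},\qquad L_2(B_k^n)\ge\tfrac12(2n)^k\qquad(k\ge1).
$$
Put $\alpha=\log_n(2n)=1+1/\log_2n$. For $x\ge4n^2$, choose $k$ with $4n^{k+1}\le x<4n^{k+2}$. Then
$$
f_{2,B}(x)\ge\tfrac12(n^k)^\alpha\ge\tfrac12\Big(\frac{x}{4n^2}\Big)^{\alpha}.
$$
This completes the proof of Theorem~\ref{T1}. \qed

\medskip

{\em Proof of Corollary~\ref{C}.} (a) A law of length at most $x$ is trivial in $B(m,n)$ for some $m\ge 2$. The faces of a reduced diagram $\D$ for it give a product with $\sum|Y_i|=S(\D)/n$. Now apply \eqref{mass}, which does not depend on $m$.

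(b) Apply Theorem~\ref{T1} with $\eta=1/2$, and note that $1.5/\log_2n'<1/\log_2n$. \qed

\section{Proof of Theorem~\ref{T3}}

We recall some facts from \cite[Lemmas 3.1, 3.2 and the proof of Lemma 3.3]{GI}, which rest on \cite{G80,GH}. The rules
$$
b\mapsto(a,c),\quad c\mapsto(a,d),\quad d\mapsto(1,b),\quad aba\mapsto(c,a),\quad aca\mapsto(d,a),\quad ada\mapsto(b,1)
$$
define an embedding $\psi:H\to\Ga\times\Ga$, where $H$ is the subgroup of index $2$ in $\Ga$ generated by these six elements. Conjugation by $a$ interchanges the coordinates. For every word $V$ we have
\begin{equation}\label{ps}
\psi(\sigma(V))=(\tau(V),V),\qquad\text{where}\quad \tau: a\mapsto d,\ b\mapsto1,\ c\mapsto a,\ d\mapsto a .
\end{equation}

Let $U$ be a product of the six words above that is trivial in $\Ga$, and let $(U_0,U_1)$ be the pair of words obtained from it by these rules. Then $U_0,U_1$ are trivial in $\Ga$, and in the free group
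\begin{equation}\label{dec}
U=a\,\sigma(U_0)\,a\,\sigma(U_1)\,U' .
\end{equation}
Here $U'$ is a consequence of a fixed finite set of relators of \eqref{prG}, and this set defines a group with quadratic Dehn function.

\medskip

{\em The upper bound.} We refine the recursion of \cite{GI} by using the length contraction of \cite{G84}, in the weighted form introduced by Bartholdi \cite{Ba}.

As in \cite{GI}, allow the additional relators $\sigma^i(a^2)$. Give weight $2^i$ to $\sigma^i(R)$ for $R\in\{a^2,(ad)^4,(adacac)^4\}$, and weight $1$ to $b^2,c^2,d^2,bcd$. Let $\Omega(W)$ be the least total weight of an expression of $W$ as a product of conjugates of these words and their inverses. Then $\Omega(\sigma(W))\le2\Omega(W)$.

A relator of weight $2^i$ has length at most $24\cdot2^i$. Also, $\sigma^i(a)$ is a palindrome of length $2^{i+1}-1$, so $\sigma^i(a^2)$ is a product of $2^{i+1}-1$ conjugates of squares of letters. By \eqref{L1},
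\begin{equation}\label{LO}
L_1(W)\le|W|/2+12\,\Omega(W).
\end{equation}

Define a second length $\|W\|$ by giving the letters $a,b,c,d$ and their inverses the lengths $3,5,4,3$ respectively. Let $W$ be a nonempty word that is trivial in $\Ga$. Use at most $3|W|$ relators of weight $1$ to make the cyclic word $W$ positive, to delete squares of letters, and to replace products of two of the letters $b,c,d$ by the third. Neither length increases. We arrive at a word
$$
U=ag_1ag_2\cdots ag_r,\qquad g_i\in\{b,c,d\},
$$
with $r$ even, possibly $r=0$.

Each $g_i$ contributes at most one letter to each of $U_0,U_1$. For $g_i=b,c,d$, these letters have total new length $7,6,5$, while $\|ag_i\|=8,7,6$. Therefore
$$
|U_0|,|U_1|\le|W|/2,\qquad \|U_0\|+\|U_1\|\le\tfrac78\|W\| .
$$
In \eqref{dec} we may assume that $|U'|\le4|W|+2$. So there is a constant $C$ such that
$$
\Omega(W)\le2\Omega(U_0)+2\Omega(U_1)+C|W|^2 .
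$$
By induction on $|W|$ we obtain $\Omega(W)\le8C|W|\,\|W\|$. Indeed, the induction hypothesis bounds the right side by
$$
2\cdot8C\cdot\tfrac12|W|\cdot\tfrac78\|W\|+C|W|^2\le8C|W|\,\|W\| .
$$
Together with \eqref{LO}, this gives $f_{1,\Ga}(x)\preccurlyeq x^2$.

\medskip

{\em The lower bound.} The subgroup $E=\langle a,d\rangle$ of $\Ga$ is dihedral of order $8$, and its elements have length at most $4$. For $g\in\Ga$, let $\nu(g)$ be the least length of an element of $gE$. Then $|g|-4\le\nu(g)\le|g|$.

Every $g\in\Ga$ equals $h$ or $ha$ for a unique $h\in H$. If $\psi(h)=(h_0,h_1)$, put
$$
\Phi(g)=(\nu(h_0),\nu(h_1))\in\mathbb R^2 .
$$
Multiplying $g$ on the right by a generator changes each coordinate of $\Phi(g)$ by at most $5$. Thus a word that is trivial in $\Ga$, read from a vertex $g$, determines a closed polygon in the plane. Consider its signed area. This area is unchanged by free reduction. For a product of conjugates of relators and their inverses, it is a signed sum of the areas of these relators, read from suitable vertices.

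The seven relators $a^2,b^2,c^2,d^2,bcd,(ad)^4,(adacac)^4$ have areas bounded in absolute value by a constant $C'$. Every other relator has the form $\sigma(V)$ with $V$ a positive word. In $\Ga$, each prefix of $\sigma(V)$ equals $\sigma(V')$ or $\sigma(V')a$ for a prefix $V'$ of $V$. Since $\tau(V')\in E$, formula \eqref{ps} has the following consequence. The first coordinate of $\Phi$ is constant along $\sigma(V)$ read from $h\in H$, and the second is constant along $\sigma(V)$ read from $ha$. So these relators have area $0$. Hence the area of any trivial word $W$ is at most $C'L_2(W)$ in absolute value.

As $\Ga$ is infinite, it has a positive geodesic word of any given length $x$. Append at most four letters $a,d$ to it to obtain a word $V$ with $\tau(V)=1$ in $\Ga$. Then $t=\nu(V)\ge x-4$. The words $Y=\sigma(V)$ and $Z=aYa^{-1}$ satisfy $\psi(Y)=(1,V)$ and $\psi(Z)=(V,1)$. So $W=ZYZ^{-1}Y^{-1}$ is trivial in $\Ga$, and $|W|\le12(x+4)+4$.

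The polygon of $W$, read from $1$, passes through $(0,0),(t,0),(t,t),(0,t)$. By the previous paragraphs, one coordinate is constant between each of these points and the next. Its area is therefore $t^2$. Thus $L_2(W)\ge(x-4)^2/C'$ for $x\ge4$, and $x^2\preccurlyeq f_{2,\Ga}(x)$. Theorem~\ref{T3} is proved. \qed

\end{document}
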